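\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,esint,enumitem}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbf X}
\newcommand{\Xb}{\overline{\mathbf X}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\Sol}{\mathbf S}
\newcommand{\G}{\mathcal G}
\newcommand{\Res}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator*{\essup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Upscaling of Forchheimer gas flows]{Quantitative upscaling of gaseous flows of Forchheimer-type in log-normal porous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
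We consider isentropic gas flows of Forchheimer-type in random porous media whose coefficients are log-normal, hence neither bounded nor bounded away from zero. We prove that, with overwhelming probability, the density is within a power of the correlation length of the density of a deterministic effective flow. Gravity, vacuum and volumetric outflow are allowed, and the power does not depend on the statistics of the medium. A sample of size $R$ determines the effective law with error $R^{-n/2+\delta}$, and the exponent $n/2$ is optimal. For regular effective flows the two-scale expansion has every order below $1/2$. The proof uses the Gaussian isoperimetric inequality in place of the linearized equation. It therefore also gives algebraic rates in the stochastic homogenization of the $p$-Laplacian, for all $1<p<\infty$ and all dimensions $n\ge2$.
\end{abstract}

\maketitle
\tableofcontents

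\section{Introduction and the model}\label{intro}

A gas of density $\rho$, pressure $\mathsf p$ and velocity $\vec v$ that moves slowly through a porous medium obeys Darcy's law $a_0\vec v=-\nabla\mathsf p+\rho\vec g$, where $\vec g$ is gravity. At higher speeds the resistance is no longer linear, and one uses instead
\begin{equation}\label{law}
g(x,\rho|\vec v|)\,\vec v=-\nabla\mathsf p+\rho\vec g,\qquad g(x,s)=\sum_{i=0}^N a_i(x)s^{\alpha_i},\quad a_i(x)>0 .
\end{equation}
We call \eqref{law} a \emph{Forchheimer law} if $0=\alpha_0<\dots<\alpha_N$. This includes the two-term, three-term and power laws. Unless stated otherwise, we allow all exponents $-1<\alpha_0<\dots<\alpha_N$ with $N\ge0$.

Forchheimer flows of slightly compressible fluids in heterogeneous media were analyzed in \cite{CH}, and those of isentropic gases in homogeneous media in \cite{CHK1}. Celik, Hoang and Kieu \cite{CHK} then treated gases in heterogeneous media. Their short-time a priori estimates require only integrals of the coefficients, and no pointwise bounds. This matters because the standard model of natural permeability is a log-normal random field \cite{Freeze}. In such a medium the coefficients oscillate on a small scale and are known only statistically. One must therefore ask whether the model predicts a definite flow, by which law, and with what error. We answer these questions here.

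Let $\X(x,\cdot)$ be the inverse of the map $q\mapsto g(x,|q|)q$ of $\R^n$, $n\ge2$. Denote
\begin{equation}\label{exps}
p=\frac{2+\alpha_N}{1+\alpha_N},\quad P=\max\Big\{2+\alpha_0,\frac{2+\alpha_0}{1+\alpha_0}\Big\},\quad \beta=\frac1{P-1},\quad \mu=\min\Big\{1,\frac nP\Big\},
\end{equation}
and let $p'$, $P'$ be the conjugate exponents. Forchheimer laws have $p\le2$, $P=2$ and $\beta=\mu=1$. For $N=0$ one has $\X(x,y)=a_0(x)^{1-p}|y|^{p-2}y$, and every $p\in(1,\infty)$ occurs.

\medskip\noindent\emph{The equation for gases.}
Let $\mathsf p=c\rho^\gamma$ with $\gamma\ge1$, and let $\phi$ be the porosity. As in \cite{CHK}, put $\lambda=1/(\gamma+1)$ and write $\rho=u^\lambda$. In suitable units $\rho\nabla\mathsf p=\nabla u$, so \eqref{law} and conservation of mass give
\[
\rho\vec v=-\X(x,\nabla u+\Z(u)),\qquad \phi\,(u^\lambda)_t=\nabla\cdot\X(x,\nabla u+\Z(u)),\qquad \Z(u)=-u^\theta\vec g,
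\]
with $\theta=2\lambda$. We allow any $\lambda,\theta\in(0,1]$ and any $\vec g\in\R^n$.

\medskip\noindent\emph{The boundary condition.}
The gas occupies a bounded domain $U$ with $C^1$ boundary $\Gamma$ and outward normal $\vec\nu$. We prescribe the volumetric flux $\vec v\cdot\vec\nu=\psi\ge0$. This covers impermeable walls and production.

\medskip\noindent\emph{The random medium.}
Let $W$ be a vector-valued white noise on $\R^n$, let $\mathsf k$ be a smooth matrix-valued kernel supported in the unit ball, and let $\G=\mathsf k*W$. Throughout the paper,
\begin{equation}\label{medium}
a_i(x)=e^{F_i(\G(x))},\qquad \phi(x)=e^{F(\G(x))},\qquad\text{with $F_0,\dots,F_N,F$ Lipschitz.}
\end{equation}
Affine $F_i$ give jointly log-normal coefficients of arbitrary variance. For a correlation length $\ep>0$, put $\phi_\ep(x)=\phi(x/\ep)$ and $\X_\ep(y)=\X(x/\ep,y)$. With $U_T=U\times(0,T)$, the problem is
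\begin{equation}\label{Pe}
\begin{cases}
\phi_\ep\,(u_\ep^\lambda)_t=\nabla\cdot\X_\ep(\nabla u_\ep+\Z(u_\ep))&\text{in }U_T,\\
\X_\ep(\nabla u_\ep+\Z(u_\ep))\cdot\vec\nu+\psi u_\ep^\lambda=0&\text{on }\Gamma\times(0,T),\\
u_\ep(\cdot,0)=u_0&\text{in }U.
\end{cases}
\end{equation}

We construct a deterministic law $\Xb$. The \emph{effective problem} is \eqref{Pe} with $\bar\phi=\E\phi$ and $\Xb$ in place of $\phi_\ep$ and $\X_\ep$. Our main result is that its solution $u$ satisfies
\begin{equation}\label{main}
\essup_{0<t<T}\|u_\ep^\lambda(t)-u^\lambda(t)\|_{L^1(U)}\le\ep^\kappa
\end{equation}
outside an event whose probability is smaller than any power of $\ep$. The time $T$ is arbitrary, the data may be large and may contain vacuum, and $\kappa>0$ depends only on $n,\alpha_0,\alpha_N,\lambda,\theta$.

Upscaling of Forchheimer laws was studied by asymptotic expansions and numerically in \cite{AGO,ABEI}. Convergence without a rate for steady problems belongs to the theory of Dal Maso and Modica \cite{DM}; see \cite{RR} for degenerate weights. For linear equations, rates are well understood \cite{GNO1,GNO2,AKM}, including the log-normal case \cite{CGQ}. For uniformly elliptic nonlinear equations of quadratic growth, Armstrong and Smart \cite{AS} proved an algebraic rate, and Fischer and Neukamm \cite{FN} the optimal ones. The closest work is that of Clozeau and Gloria \cite{CG}. They obtain optimal rates for non-degenerate fluxes such as $A(x)(1+|y|^{p-2})y$, where $A$ is uniformly elliptic, $p\ge2$, and $p$ is restricted if $n>3$. Forchheimer laws with $N\ge1$ lie outside these results, even with bounded coefficients, because their ellipticity is lost at large gradients. The $p$-Laplacian lies outside them too. We know of no earlier algebraic rate in random media for either of these, or for the evolution problem \eqref{Pe}.

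The obstacle in \cite{CG} is the linearized equation, whose coefficients depend on the solution and may degenerate. We never linearize. By Gaussian isoperimetry, a typical medium can be changed slightly so that a given average of the solution crosses its median. Monotonicity bounds the effect of this finite change by the largest energy density $E$ of the \emph{unchanged} solution. The resulting control of averages then bounds $E$ by a smaller power of itself. Closing such a loop by Widman's hole-filling is an idea from the linear theory \cite{GNO2}, also used in \cite{CG}.

Section \ref{prelim} collects inequalities for the law, for steady flows and for the medium. In Section \ref{cellsec} we estimate the cell problem (Theorem \ref{cell}) and construct $\Xb$ (Theorem \ref{eff}). For Forchheimer laws, a sample of size $R$ gives $\Xb$ with error $R^{-n/2+\delta}$, and $n/2$ cannot be improved (Remark \ref{opt}). Section \ref{twosec} contains the two-scale expansion and the rate for steady flows (Theorem \ref{steady}). In Section \ref{timesec} we prove \eqref{main} as Theorem \ref{gas}. Theorem \ref{half} gives the error $\ep^{1/2-\delta}$, also for the mass flux, when the law is of Forchheimer type and $u$ is regular. Example \ref{ex} treats the ideal gas and the $p$-Laplacian, and Remark \ref{limits} lists what is not proved.

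\section{Preliminary inequalities}\label{prelim}

Positive constants $C,c$ may depend on $n$, the exponents, the statistics of the medium and the data. When they are exponents of $M$, $L$, $m$, $\ell$, $\tau$ or $\ep$, they depend only on $n,\alpha_0,\alpha_N,\lambda,\theta$. The cube with center $x$ and side $r$ is $Q_r(x)$, and $Q_r=Q_r(0)$. We write $f_r(x)=\fint_{Q_r(x)}f$ when the subscript is a length $r$ or $2r$. The weight that measures the degeneracy of the medium is
\[
\omega(x)=\max_i\max\{a_i(x),1/a_i(x)\}.
\]

\subsection{The constitutive law}
For a point $x$ and vectors $y,\tilde y$, we use the notation
\begin{equation}\label{nota}
\begin{gathered}
q=\X(x,y),\quad \tilde q=\X(x,\tilde y),\quad e=y\cdot q,\quad \tilde e=\tilde y\cdot\tilde q,\\
D=(y-\tilde y)\cdot(q-\tilde q)\ge0,\qquad m=1+e+\tilde e .
\end{gathered}
\end{equation}

\begin{lemma}\label{alg}
One has, for any $L\ge4$,
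\begin{gather}
|q|^{p'}\le\omega e,\qquad e\le\omega^{p-1}|y|^p,\qquad |y|^p\le C\omega^C(1+e),\label{a1}\\
\tilde e\le C(e+D),\qquad D\le C(e+\tilde e),\label{a2}\\
m^{-1/p}|y-\tilde y|+m^{-1/p'}|q-\tilde q|\le C\omega^C(D/m)^{1/P},\label{a3}\\
|y-\tilde y|+|y-\tilde y|^p+|q-\tilde q|\le C\omega^Cm^{1/P'}D^{1/P},\qquad |q-\tilde q|\le C\omega^Cm|y-\tilde y|^\beta,\label{a4}\\
|y||q-\tilde q|\le C(LeD)^{1/2}+CL^{-1-\alpha_0}D.\label{a5}
\end{gather}
\end{lemma}

\begin{proof}
We get \eqref{a1} from $e=\sum a_i|q|^{2+\alpha_i}=|y||q|$ and $p'=2+\alpha_N$. Let $s=|q|+|\tilde q|>0$ and $\vartheta=|q-\tilde q|/s\le1$. Summing the standard inequalities for the maps $q\mapsto|q|^{\alpha_i}q$ gives
\[
D\simeq g(x,s)s^2\vartheta^2,\qquad |y-\tilde y|\simeq g(x,s)s\vartheta,\qquad e+\tilde e\simeq g(x,s)s^2,
\]
with constants that depend only on $\alpha_0,\alpha_N$. Either $s\le4|q|$ or $\vartheta\ge1/2$, and \eqref{a2} follows.

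We verify \eqref{a3} up to powers of $\omega$. If $s\ge1$, then $g\simeq s^{\alpha_N}$ and $m\simeq s^{p'}$, so both terms on the left are comparable to $\vartheta\simeq(D/m)^{1/2}$. If $s\le1$, then $m\simeq1$ and $D\simeq s^{2+\alpha_0}\vartheta^2$. By the choice of $P$, this dominates $(s\vartheta)^P$ and $(s^{1+\alpha_0}\vartheta)^P$. The first part of \eqref{a4} follows from \eqref{a3}, $m\ge1$ and $D\le Cm$. The second follows from the first and $D\le|y-\tilde y||q-\tilde q|$.

For \eqref{a5}, note that $|y|=g(x,|q|)|q|\le(|q|/s)^{1+\alpha_0}g(x,s)s$. If $s\le L|q|$, then $g(x,|q|)\le Lg(x,s)$, which gives the first term. Otherwise $\vartheta\ge1/2$, and we get the second.
\end{proof}

\subsection{Local estimates for steady flows}

\begin{lemma}\label{local}
Let the $a_i$ be positive and Lipschitz. Let $v,\tilde v\in W^{1,p}$ solve $\nabla\cdot\X(x,\nabla v)=0$ in the larger of the concentric sets below, and use \eqref{nota} with $y=\nabla v$, $\tilde y=\nabla\tilde v$.
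\begin{enumerate}[label=\rm(\roman*)]
\item If $|\nabla\log a_i|\le1/r$ in $B_r$ for all $i$, then $\sup_{B_{r/2}}e\le C\fint_{B_r}e$.
\item There is $s_*$, depending only on $n$ and the exponents, such that $\fint_{B_{2r}}\omega^{s_*}\le K$ implies $\int_{B_r}(1+e)\le2^{-\eta}\int_{B_{2r}}(1+e)$ with $\eta=\eta(K)\in(0,1)$.
\item For every constant $k$,
\begin{gather}
\fint_{Q_r}e\le C\|\omega\|_\infty^C\fint_{Q_{2r}}\Big|\frac{v-k}r\Big|^p,\label{cac}\\
\fint_{Q_r}(|y-\tilde y|+|q-\tilde q|)^P\le C\|\omega m\|_\infty^C\fint_{Q_{2r}}\Big|\frac{v-\tilde v-k}r\Big|^{P'}.\label{cac2}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\X(x,y)=S(x,|y|)y/|y|$. Then $(1+\alpha_N)^{-1}\le s\partial_sS/S\le(1+\alpha_0)^{-1}$ and $|\nabla_x\log S|\le C/r$. These conditions are unchanged when $v$ and $\X$ are multiplied by constants. We may thus assume that $r=1$, $S(0,1)=1$, $\fint_{B_1}e=1$ and $\fint_{B_1}v=0$. Then $\|v\|_{W^{1,1}(B_1)}\le C$. For equations with this structure, Lieberman's local maximum principle and interior $C^{1,\alpha}$ estimate \cite[Section 1]{Lie} bound first $\sup_{B_{3/4}}|v|$ and then $\sup_{B_{1/2}}|\nabla v|$ in terms of $n,\alpha_0,\alpha_N$.

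(ii) Let $A=B_{2r}\setminus B_r$ and $k=\fint_Av$. Fix $1<p_1<p<p_2$ with $1/p_1-1/p_2<1/n$. Test the equation with $v-k$ times a cut-off function. For $s_*$ large, \eqref{a1}, H\"older's inequality and the Sobolev--Poincar\'e inequality on $A$ give
\[
\fint_{B_r}e\le\frac Cr\Big(\fint_Ae\Big)^{\frac1{p'}}\Big(\fint_A|v-k|^{p_2}\Big)^{\frac1{p_2}}\le C\Big(\fint_Ae\Big)^{\frac1{p'}}\Big(\fint_A|y|^{p_1}\Big)^{\frac1{p_1}}\le C\fint_A(1+e),
\]
with $C=C(K)$. Hence $\int_{B_r}(1+e)\le C\int_A(1+e)$. Add $C\int_{B_r}(1+e)$ to both sides.

(iii) Let $\zeta$ be a cut-off function between the cubes. For \eqref{cac}, test with $\zeta^p(v-k)$ and use \eqref{a1}. For \eqref{cac2}, test the difference of the equations with $\zeta^P(v-\tilde v-k)$. Since $P\ge2$, this gives $\int\zeta^PD\le Cr^{-1}\int\zeta|q-\tilde q||v-\tilde v-k|$. Now apply \eqref{a4} and H\"older's inequality.
\end{proof}

\subsection{The random medium}
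Given a large $R$, replace $W$ by the periodic extension of its restriction to $Q_R$. The resulting medium is $R$-periodic, its law is invariant under all translations, and it coincides with the original medium in $Q_{R-2}$. We work with this medium and keep the notation.

We borrow two conventions from random matrix theory. Events hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability $O(R^{-K})$ for every $K$. We write $A\prec B$ if, for every $\delta>0$, one has $A\le R^\delta B$ w.o.p. These probability bounds are uniform in all deterministic parameters, so polynomially many such statements hold simultaneously.

Put $t_R=(\log R)^{3/4}$, and write $A\lesssim B$ if $A\le Ce^{Ct_R}B$. Note that $e^{Ct_R}\prec1$, while $e^{-ct_R^2}=O(R^{-K})$ for all $K$. The $C^1$ norm of $\G$ on a unit cube has Gaussian tails. Hence $\|\G\|_{C^1}\le t_R$ w.o.p., and we always work on this event. On it,
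\begin{equation}\label{good}
\omega+\phi+\phi^{-1}+\textstyle\sum_i|\nabla\log a_i|\lesssim1 .
\end{equation}

Let $\mathcal N$ consist of $Q_R$ and of the cubes whose centers lie in $Q_R\cap R^{-n}\mathbb Z^n$ and whose sides lie in $[1,R]\cap R^{-n}\mathbb Z$. It has polynomially many elements. The average of a periodic function $f$ over any cube of side $r\in[1,R]$ is within $CR^{-n}\|f\|_\infty$ of its average over a cube of $\mathcal N$, whose side depends only on $r$ and is comparable to it.

Each $f\in\{\omega^{s_*},\phi,1/a_0\}$ has all moments and a finite range of dependence. Rosenthal's inequality gives $\E|f_r(x)-\E f|^{2j}\le C_jr^{-nj}$ for all $j$. Using $\mathcal N$, we obtain
\begin{equation}\label{lln}
\sup_{1\le r\le R}r^{n/2}\|f_r-\E f\|_\infty\prec1 .
\end{equation}

Finally, Borell's isoperimetric inequality \cite{Bor} gives the following. If $\mathcal A$ is a closed set of continuous periodic fields and $\mathbb P(\G\in\mathcal A)\ge1/2$, then
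\begin{equation}\label{borell}
\mathbb P\big(\G+\mathsf k*h\in\mathcal A\text{ for some periodic $h$ with }\|h\|_{L^2(Q_R)}\le t_R\big)\ge1-e^{-t_R^2/2}.
\end{equation}

\begin{lemma}\label{pot}
Let $f$ be $R$-periodic with mean zero, and let $0<b\le1$. If $\|f\|_\infty\le1$ and $\|f_r\|_\infty\le r^{-b}$ for $1\le r\le R$, then $\|\nabla\Delta^{-1}f\|_\infty\le CR^{1-b}\log^2R$.
\end{lemma}

\begin{proof}
The periodic kernel $\mathcal K$ of $\nabla\Delta^{-1}$ satisfies $|\mathcal K|\le C|x|^{1-n}$ and $|\nabla\mathcal K|\le C|x|^{-n}$ in $Q_R$. Hence $\|\mathcal K-\mathcal K(\cdot+z)\|_{L^1(Q_R)}\le C(1+|z|)\log R$. Write $f=(f-f_{r_0})+\sum(f_r-f_{2r})$, where $r$ runs over $R/2,R/4,\dots,r_0$ and $r_0\in[1,2)$. The function $f_{2r}$ is an average of translates of $f_r$ by vectors of length at most $Cr$. Therefore $|\mathcal K*(f_r-f_{2r})|\le Cr^{1-b}\log R$. In the same way $|\mathcal K*(f-f_{r_0})|\le C\log R$.
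\end{proof}

\section{Estimates for the cell problem}\label{cellsec}

We have $\X=\nabla_y\Phi$, where $\Phi(x,\cdot)$ is strictly convex and $\Phi(x,0)=0$. For $\xi\in\R^n$, let $\Phi_R(\xi)$ be the minimum of $\fint_{Q_R}\Phi(x,\xi+\nabla\varphi)$ over periodic $\varphi\in W^{1,p}$ of mean zero, and let $\varphi_\xi$ be the minimizer. Denote
\[
y_\xi=\xi+\nabla\varphi_\xi,\qquad q_\xi=\X(x,y_\xi),\qquad \X_R(\xi)=\fint_{Q_R}q_\xi .
\]
Then $\nabla\cdot q_\xi=0$, and $\X_R$ is the gradient of the convex function $\Phi_R$. The skew-symmetric matrix $\sigma_\xi$ with entries $\Delta^{-1}(\partial_jq_{\xi,i}-\partial_iq_{\xi,j})$ satisfies $\nabla\cdot\sigma_\xi=q_\xi-\X_R(\xi)$. From $\fint y_\xi\cdot q_\xi=\xi\cdot\X_R(\xi)$, \eqref{a1} and H\"older's inequality,
\begin{equation}\label{basic}
\fint_{Q_R}y_\xi\cdot q_\xi\le|\xi|^p\fint_{Q_R}\omega^{p-1},\qquad |\X_R(\xi)|\le|\xi|^{p-1}\fint_{Q_R}\omega^{p-1}.
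\end{equation}

\begin{theorem}\label{cell}
Let $M=1+|\xi|$. One has, uniformly in $\xi\in\R^n$,
\begin{gather}
\|y_\xi\|_\infty^p+\|q_\xi\|_\infty^{p'}\prec M^p,\label{lip}\\
\sup_{1\le r\le R}r^{n/P}\big(\|(y_\xi)_r-\xi\|_\infty+\|(q_\xi)_r-\E\X_R(\xi)\|_\infty\big)\prec M^p,\label{avg}\\
\|\varphi_\xi\|_\infty+\|\sigma_\xi\|_\infty\prec M^pR^{1-\mu}.\label{corr}
\end{gather}
\end{theorem}

\begin{proof}
We drop the index $\xi$ and put $v=\xi\cdot x+\varphi$, $e=y\cdot q$. Define the random numbers
\[
E=M^p+\|e\|_\infty,\qquad E(r)=M^p+\|e_r\|_\infty,\qquad \Theta(r)=\big(E(r)+Er^{-n}\big)^{1/P'}(Er^{-n})^{1/P}.
\]
They are finite by Lemma \ref{local}(i).

\medskip\noindent\textit{Step 1: a finite change of the medium.}
Let $\|h\|_{L^2(Q_R)}\le t_R$ and $d=|\mathsf k*h|$, so that $\|d\|_\infty+\|d\|_{L^2(Q_R)}\le Ct_R$. Let $\tilde g,\tilde y,\tilde q$ be the law and the cell solution for the field $\G+\mathsf k*h$. The weight of this medium is also $\lesssim1$. Put $\hat y=\tilde g(x,|q|)q$. Then $|\hat y-y|\lesssim d|\hat y|$, and $\hat y\cdot q$ is comparable to $e$ in the sense of $\lesssim$. We apply Lemma \ref{alg} in the new medium to $\hat y$ and $\tilde y$, with $D=(\hat y-\tilde y)\cdot(q-\tilde q)$.

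The field $y-\tilde y$ is the gradient of a periodic function, and $q-\tilde q$ is divergence-free. Together with \eqref{a5}, this gives
\[
\int_{Q_R}D=\int_{Q_R}(\hat y-y)\cdot(q-\tilde q)\lesssim\int_{Q_R}d\,(LeD)^{1/2}+L^{-1-\alpha_0}\int_{Q_R}D .
\]
We choose $L\lesssim1$ so that the last term is absorbed, and obtain $\int_{Q_R}D\lesssim\int_{Q_R}d^2e\lesssim E$. By \eqref{a2}, $m\lesssim1+e+D$. Hence $D_1=D+d^2m$ also satisfies $\int_{Q_R}D_1\lesssim E$. Since $|\hat y-y|+|\hat y-y|^p\lesssim dm\lesssim m^{1/P'}D_1^{1/P}$, inequality \eqref{a4} yields
\[
|y-\tilde y|+|y-\tilde y|^p+|q-\tilde q|\lesssim m^{1/P'}D_1^{1/P}.
\]
By H\"older's inequality, for every cube $Q$ of side $r\in[1,R]$,
\begin{equation}\label{sens}
\fint_Q\big(|y-\tilde y|+|y-\tilde y|^p+|q-\tilde q|\big)\lesssim\Theta(r).
\end{equation}
The right-hand side involves only the unchanged medium.

\medskip\noindent\textit{Step 2: concentration.}
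Let $Q\in\mathcal N$ have side $r$, and let $\mathcal F(\G)$ be a component of $\fint_Qy$ or of $\fint_Qq$. It depends continuously on $\G$. By stationarity it has a median $\mathsf m$ that does not depend on the position of $Q$. Apply \eqref{borell} to the sets $\{\mathcal F\le\mathsf m\}$ and $\{\mathcal F\ge\mathsf m\}$. Then w.o.p., for all these $Q$ and $\mathcal F$, there are $h_\pm$ as in Step 1 with
\[
\mathcal F(\G+\mathsf k*h_-)\le\mathsf m\le\mathcal F(\G+\mathsf k*h_+).
\]
By \eqref{sens}, $|\mathcal F(\G)-\mathsf m|\lesssim\Theta(r)$. For the components of $y$ we also get $|\mathcal F(\G)-\mathsf m|^p\lesssim\Theta(r)$. These bounds pass from $\mathcal N$ to all cubes, because $\|y\|_\infty^p+\|q\|_\infty\lesssim E$ and $\Theta(r)\ge ER^{-n}$. Thus $y_r$ and $q_r$ are uniformly close to constants. Their means over a period are $\xi$ and $\X_R(\xi)$, so for $1\le r\le R$,
\begin{equation}\label{conc}
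\|y_r-\xi\|_\infty+\|y_r-\xi\|_\infty^p+\|q_r-\X_R(\xi)\|_\infty\lesssim\Theta(r).
\end{equation}
Taking $Q=Q_R$, we also see that $\X_R(\xi)$ is at distance $\lesssim\Theta(R)$ from a deterministic vector.

\medskip\noindent\textit{Step 3: the energy at the scale $\varrho=(E/M^p)^{1/n}$.}
We claim that
\begin{equation}\label{meso}
E(\varrho)\lesssim M^p .
\end{equation}
If $\varrho>R$, this follows from \eqref{basic}. Let $1\le r\le\varrho\le R$. On a cube of side $2\varrho$ we have $\fint|v-v_r|^p\lesssim r^pE(\varrho)$ by \eqref{a1}. Also $\nabla v_r=y_r$. Therefore \eqref{cac} and \eqref{conc} give
\[
E(\varrho)\lesssim M^p+(r/\varrho)^pE(\varrho)+\Theta(r).
\]
Choose $L\lesssim1$ so large that the middle term is absorbed when $r=\varrho/L$. If $\varrho<L$, then $E\lesssim M^p$ and \eqref{meso} is clear. Otherwise this $r$ is admissible. We have $E(r)\le L^nE(\varrho)$ and $Er^{-n}=L^nM^p$. Hence $E(\varrho)\lesssim M^p+E(\varrho)^{1/P'}M^{p/P}$, which implies \eqref{meso}.

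\medskip\noindent\textit{Step 4: closing the estimate.}
Fix $\delta\in(0,1)$ and suppose that $\varrho>R^\delta$. By \eqref{lln} and periodicity, w.o.p. the average of $\omega^{s_*}$ over every ball of radius at least $R^\delta$ is bounded by a fixed constant. We apply Lemma \ref{local}(i) on balls of radius $c/t_R$, and then iterate Lemma \ref{local}(ii) from radius $R^\delta$ to radius $\varrho$. With \eqref{meso}, this yields
\[
M^p\varrho^n=E\lesssim M^p+\sup_x\int_{B_{R^\delta}(x)}(1+e)\lesssim M^p+(R^\delta/\varrho)^\eta\varrho^nM^p .
\]
Hence $\varrho\lesssim R^\delta$ in all cases. As $\delta$ is arbitrary, $E\prec M^p$, and \eqref{lip} follows from \eqref{a1}.

Consequently $\Theta(r)\le2Er^{-n/P}\prec M^pr^{-n/P}$. By \eqref{basic}, $\E|\X_R(\xi)|^2\le CM^{2p}$. So the exceptional event contributes negligibly to $\E\X_R(\xi)$, and this mean can serve as the deterministic vector in Step 2. Now \eqref{conc} gives \eqref{avg}. Finally, $\varphi=\Delta^{-1}\nabla\cdot(y-\xi)$, so Lemma \ref{pot} applied to $y-\xi$ and $q-\X_R(\xi)$ gives \eqref{corr}.
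\end{proof}

\begin{theorem}\label{eff}
The limit $\Xb=\lim_{R\to\infty}\E\X_R$ exists locally uniformly, and
\begin{equation}\label{rve}
|\X_R(\xi)-\Xb(\xi)|\prec(1+|\xi|)^CR^{-\mu\beta}.
\end{equation}
For a Forchheimer law one has, uniformly for $\xi$ in bounded sets,
\begin{equation}\label{rve2}
|\X_R(\xi)-\Xb(\xi)|\prec R^{-n/2}.
\end{equation}
Moreover, $\Xb$ is the gradient of a convex function $\overline\Phi\ge0$ with $\overline\Phi(0)=0$, and
\begin{gather}
|\Xb(\xi)|\le C|\xi|^{p-1},\qquad \Xb(\xi)\cdot\xi\ge c|\xi|^p-C,\label{b1}\\
\mathsf d+\mathsf d^{p'}\le C\bar m^{1/P'}\bar D^{1/P},\qquad \mathsf d\le C\bar m|\xi-\tilde\xi|^\beta,\label{b2}
\end{gather}
where $\mathsf d=|\Xb(\xi)-\Xb(\tilde\xi)|$, $\bar D=(\Xb(\xi)-\Xb(\tilde\xi))\cdot(\xi-\tilde\xi)$ and $\bar m=(1+|\xi|+|\tilde\xi|)^p$.
\end{theorem}

\begin{proof}
Let $R\le\tilde R\le2R$, and build both periodic media from the same white noise. They coincide in $Q_{R/2}$. Mark the cell solution of period $\tilde R$ by a tilde. By \eqref{cac2}, \eqref{lip} and \eqref{corr}, $\fint_{Q_{R/8}}|q-\tilde q|\prec M^CR^{-\mu\beta}$. With \eqref{avg}, this gives
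\begin{equation}\label{cauchy}
|\E\X_R(\xi)-\E\X_{\tilde R}(\xi)|\prec M^CR^{-\mu\beta}.
\end{equation}
Both sides are deterministic. Summing over dyadic scales proves that the limit exists. Then \eqref{avg} with $r=R$ gives \eqref{rve}.

Let now $P=2$ and let $\xi$ be bounded. Put $w=\varphi-\tilde\varphi$ and $I(\varrho)^2=\fint_{Q_\varrho}(|y-\tilde y|+|q-\tilde q|)^2$. By \eqref{avg}, $\|\nabla w_r\|_\infty\prec r^{-n/2}$. Splitting $w=(w-w_r)+w_r$ in \eqref{cac2}, we get
\[
I(\varrho)\prec(r/\varrho)I(3\varrho)+r^{-n/2}\qquad\text{for }1\le r\le\varrho\le R/8 .
\]
Take $r=R^{1-\delta}$ and iterate a fixed number $j>n/(2\delta)$ of times, starting from $I(R/8)\prec1$. The result is $I(3^{-j}R/8)\prec R^{-(1-\delta)n/2}$. As $\delta$ is arbitrary, \eqref{cauchy} holds with $R^{-n/2}$ on the right, and \eqref{rve2} follows.

The function $\overline\Phi$ is the limit of $\E\Phi_R$. Write $\langle\cdot\rangle=\E\fint_{Q_R}$. The first part of \eqref{b1} follows from \eqref{basic}. The second follows from $|\xi|\le\langle|y_\xi|\rangle\le C\langle1+y_\xi\cdot q_\xi\rangle^{1/p}$. For \eqref{b2}, use \eqref{nota} with $y=y_\xi$ and $\tilde y=y_{\tilde\xi}$. Then $\langle m\rangle\le C\bar m$, and $\langle D\rangle\to\bar D$ as $R\to\infty$. For $0<b\le1/P$, \eqref{a3} gives $|q-\tilde q|\le C\omega^Cm^{(1/p'-b)_+}D^b$. The last two exponents add up to less than $1$, so H\"older's inequality yields $\mathsf d\le C\bar m^{(1/p'-b)_+}\bar D^b$. Taking $b=1/P$ and $b=1/(Pp')$ proves the first part of \eqref{b2}, which implies the second.
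\end{proof}

\begin{remark}\label{opt}
The exponent $n/2$ in \eqref{rve2} cannot be increased. Let $a_i=\bar a_ie^{\G}$, with $\G$ scalar and $\int\mathsf k=1$. Adding the constant $s=R^{-n/2}$ to $W$ is a shift of norm $1$ in $L^2(Q_R)$. By the Cameron--Martin formula it preserves overwhelming probability, and it turns $\X_R(\xi)$ into $\X_R(e^{-s}\xi)$. A larger exponent would therefore give $\Xb(e^{-s}\xi)-\Xb(\xi)=o(s)$ locally uniformly. Then $\Xb$ would be constant on rays, which contradicts \eqref{b1}.
\end{remark}

\section{Two-scale expansion and steady flows}\label{twosec}

From now on $R=C_U/\ep$, where $C_U$ is so large that $U/\ep\subset Q_{R/2}$. The periodic and the original media then give the same problem in $U$. We call a vector field $\Sol$ \emph{solenoidal} if it is bounded and $\int_U\Sol\cdot\nabla\zeta=0$ for all $\zeta\in W^{1,1}(U)$, at each time if it depends on time.

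Let $f=\phi$ or $f=1/a_0$. By \eqref{lln} and Lemma \ref{pot} with $b=1$, the function $f(x/\ep)-\E f$ is the sum of a constant and a divergence, where the constant and the vector field are both of size $\prec\ep$. Integrating by parts, we have, simultaneously for all $\zeta$,
\begin{equation}\label{weak}
\Big|\int_U(f(x/\ep)-\E f)\zeta\Big|\prec\ep\|\zeta\|_{W^{1,1}(U)}.
\end{equation}

The next lemma is a localized two-scale expansion of the kind used in \cite{FN,CG}.

\begin{lemma}\label{two}
Let $\mathcal O$ be $U$ or $U_T$, let $M\ge1$, and let $Y$ be a deterministic vector field with $\|Y\|_{L^\infty(\mathcal O)}+\|Y\|_{H^1(\mathcal O)}\le M$. Then there are a Lipschitz function $\chi$ and a solenoidal field $\Sol$ on $\mathcal O$ such that, with $\Res=\X_\ep(Y+\nabla\chi)-\Xb(Y)-\Sol$,
\[
\ep^{-\mu}\|\chi\|_\infty+\ep^{-\mu/2}\|\chi_t\|_\infty+\|\nabla\chi\|_\infty+\|\Res\|_\infty+\ep^{-\mu\beta^2/2}\|\Res\|_{L^2(\mathcal O)}\prec M^C .
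\]
\end{lemma}

\begin{proof}
Extend $Y$ to the whole space with comparable norms, and let $\ell=\ep^{\mu/2}$. Take a smooth partition of unity $\{\eta_k\}$ on $\mathcal O$, subordinate to a lattice of overlapping cubes $K_k$ of side $2\ell$, with derivatives bounded by $C/\ell$. Let $\xi_k=\fint_{K_k}Y$ and
\[
(y_k,q_k,\varphi_k,\sigma_k)(x)=(y_{\xi_k},q_{\xi_k},\ep\varphi_{\xi_k},\ep\sigma_{\xi_k})(x/\ep).
\]
The $\xi_k$ are deterministic and polynomially many. So, for all $k$ at once, Theorems \ref{cell} and \ref{eff} give
\[
|y_k|+|q_k|\prec M^C,\qquad |\varphi_k|+|\sigma_k|\prec M^C\ell^2,\qquad |\X_R(\xi_k)-\Xb(\xi_k)|\prec M^C\ell^{2\beta}.
\]
Choose $\zeta\in C_c^\infty(U)$ with $0\le\zeta\le1$, $|\nabla\zeta|\le C\ell^{-2}$, and $\zeta=1$ at distance more than $\ell^2$ from $\Gamma$. Define
\[
\chi=\sum_k\eta_k\varphi_k,\qquad \Sol=\nabla\cdot\Big(\zeta\sum_k\eta_k\sigma_k\Big).
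\]
Skew-symmetry of $\sigma_k$ makes $\Sol$ solenoidal, and all the stated bounds in $L^\infty$ follow at once.

Let $K_k^*$ be the union of the cubes that meet $K_k$, and let $h_k=\ell+(\fint_{K_k^*}|Y-\xi_k|^2)^{1/2}\le CM$. Poincar\'e's inequality gives $\sum_k|K_k|h_k^2\le CM^2\ell^2$. If $K_j$ meets $K_k$, then $|\xi_j-\xi_k|\le Ch_k$. Applying \eqref{cac2} to $\xi_j\cdot x+\varphi_j$ and $\xi_k\cdot x+\varphi_k$, we get
\[
\fint_{K_k}(|y_j-y_k|+|q_j-q_k|)^2\prec M^Ch_k^{2\beta}.
\]
In $K_k$, outside the boundary layer,
\begin{align*}
Y+\nabla\chi-y_k&=\sum_j\big[\eta_j(y_j-y_k)+\eta_j(Y-\xi_j)+\varphi_j\nabla\eta_j\big],\\
\Xb(Y)+\Sol-q_k&=\sum_j\big[\eta_j(q_j-q_k)+\eta_j(\Xb(Y)-\X_R(\xi_j))+\sigma_j\nabla\eta_j\big].
\end{align*}
With \eqref{b2}, both right-hand sides have mean square $\prec M^Ch_k^{2\beta}$. Since $q_k=\X_\ep(y_k)$, the second part of \eqref{a4} shows that $\Res$ has mean square $\prec M^Ch_k^{2\beta^2}$ there. We sum over $k$ by Jensen's inequality and add the boundary layer, whose measure is at most $C\ell^2$. This gives $\|\Res\|_{L^2}^2\prec M^C\ell^{2\beta^2}$.
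\end{proof}

We next remove the regularity assumption on $Y$ when it comes from a solution. The use of inward translations and convexity for this purpose goes back to Savar\'e \cite{Sav}.

\begin{lemma}\label{rec}
Let $L\ge1$, and let $Z:\R\to\R^n$ be $L$-Lipschitz with $|Z(0)|\le L$. Let $V$ be deterministic with $\|V\|_{W^{1,p}(U)}\le L$, and suppose that $J=\Xb(\nabla V+Z(V))$ satisfies
\begin{equation}\label{divJ}
\Big|\int_UJ\cdot\nabla\zeta\Big|\le L\big(\|\zeta\|_{L^p(U)}+\|\zeta\|_{L^p(\Gamma)}\big)\quad\text{for all }\zeta\in W^{1,p}(U).
\end{equation}
Then there are a Lipschitz function $v$ with $\|\nabla v\|_{L^p}\prec L^C$ and a solenoidal field $\Sol$ such that
\[
\|v-V\|_{L^p(U)}+\|v-V\|_{L^p(\Gamma)}+(\inf V-\inf v)_++\|\X_\ep(\nabla v+Z(v))-J-\Sol\|_{L^{p'}}\prec L^C\ep^c .
\]
The same holds, with deterministic $v$ and $\Sol=0$, when $\X_\ep$ is replaced by $\Xb$.
\end{lemma}

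\begin{proof}
Fix a smooth, compactly supported field $\mathbf n$ with $\mathbf n\cdot\vec\nu\le-2$ on $\Gamma$. For $|z|\le1$ and small $\ell$, the map $T_z(x)=x+\ell(\mathbf n(x)+z)$ is a diffeomorphism that sends $\overline U$ into $U$, and $DT_z=I+O(\ell)$. Let $\varpi$ be a standard mollifier on $B_1$, and put
\[
V^\ell=\int(V\circ T_z)\,\varpi(z)\,dz,\qquad Y=\nabla V^\ell+Z(V^\ell),\qquad Y_0=\nabla V+Z(V).
\]
Then $V^\ell\ge\inf V$, $\|V^\ell\|_{W^{1,p}}\le CL$, $\|V^\ell-V\|_{L^p}\le CL\ell$, and $\|Y\|_{W^{1,\infty}}\le CL^2\ell^{-C}$. The trace inequality gives $\|V^\ell-V\|_{L^p(\Gamma)}\le CL\ell^{1/p'}$.

The field $Y$ is within $CL^2\ell$ of $\int(Y_0\circ T_z)\varpi(z)\,dz$ in $L^p$. By \eqref{b1}, Jensen's inequality, a change of variables and $\overline\Phi\ge0$, we get $\int_U\overline\Phi(Y)\le\int_U\overline\Phi(Y_0)+CL^C\ell$. Using also \eqref{divJ} with $\zeta=V^\ell-V$, we find
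\[
\int_U\mathcal B\le CL^C\ell^{1/p'},\qquad\text{where }\mathcal B=\overline\Phi(Y)-\overline\Phi(Y_0)-J\cdot(Y-Y_0)\ge0 .
\]
For $0<s<1$, let $Y_s=Y+s(Y_0-Y)$. By convexity, the quantity $\bar D$ of the pair $(Y_s,Y_0)$ is at most $\mathcal B/s$. By \eqref{b1}, that of the pair $(Y,Y_s)$ is at most $Cs(|Y|+|Y_0|)^p$. Apply \eqref{b2} to both pairs, integrate, and take $s=\ell^{1/(2p')}$. This gives
\[
\|\Xb(Y)-J\|_{L^{p'}}\le CL^C\ell^c .
\]
With $v=V^\ell$ and $\ell=\ep$, the last assertion of the lemma is proved.

Now apply Lemma \ref{two} to $Y$, with $M=CL^2\ell^{-C}$, and put $v=V^\ell+\chi$. Choose for $\ell$ a power of $\ep$ with so small an exponent that all factors $\ell^{-C}$ are outweighed. Then $\|\chi\|_\infty+\|\Res\|_{L^{p'}}\prec L^C\ep^c$. By \eqref{a4}, replacing $\hat y=Y+\nabla\chi$ by $\nabla v+Z(v)$ changes $\X_\ep(\hat y)$ by $\prec L^C\ep^c$ as well. This proves the displayed estimate. Since $\Sol$ is solenoidal,
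\[
\int_U\X_\ep(\hat y)\cdot(\hat y-Y)=\int_U(\Xb(Y)+\Res)\cdot(\hat y-Y).
\]
By \eqref{a1}, \eqref{b1} and Young's inequality, $\|\hat y\|_{L^p}^p\lesssim1+\|Y\|_{L^p}^p+\|\Res\|_{L^{p'}}^{p'}\prec L^C$. The bound for $\nabla v$ follows.
\end{proof}

\begin{theorem}\label{steady}
Let $f\in L^{p'}(U)$ and $f_\Gamma\in L^{p'}(\Gamma)$ be deterministic, with $\int_Uf+\int_\Gamma f_\Gamma=0$. Let $u_\ep\in W^{1,p}(U)$ have mean zero and solve
\[
-\nabla\cdot\X_\ep(\nabla u_\ep)=f\ \text{ in }U,\qquad \X_\ep(\nabla u_\ep)\cdot\vec\nu=f_\Gamma\ \text{ on }\Gamma .
\]
Let $u$ be a solution of mean zero of the same problem for $\Xb$. Then there is $\kappa=\kappa(n,\alpha_0,\alpha_N)>0$ such that $\|u_\ep-u\|_{L^p(U)}\le\ep^\kappa$ w.o.p.
\end{theorem}

\begin{proof}
Take $v$ and $\Sol$ from Lemma \ref{rec} with $V=u$ and $Z=0$. Testing with $u_\ep$ gives $\|\nabla u_\ep\|_{L^p}\lesssim1$. For the pair $\nabla u_\ep,\nabla v$, the two equations yield
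\[
\int_UD=\int_U(J+\Sol-\X_\ep(\nabla v))\cdot\nabla(u_\ep-v)\prec\ep^c .
\]
By \eqref{a4}, $\|\nabla(u_\ep-v)\|_{L^p}\prec\ep^c$. Poincar\'e's inequality and $\|v-u\|_{L^p}\prec\ep^c$ finish the proof.
\end{proof}

\section{Estimates for the time-dependent flows}\label{timesec}

\begin{assumption}\label{data}
The data are deterministic, and $0<T<\infty$. The function $u_0\in L^\infty(U)\cap W^{1,p}(U)$ is non-negative. The function $\psi$ is non-negative, bounded, and Lipschitz in $t$ uniformly in $x\in\Gamma$.
\end{assumption}

A \emph{weak solution} of \eqref{Pe} is a non-negative $u_\ep\in L^\infty(U_T)\cap L^p(0,T;W^{1,p}(U))$ such that, with $\A_\ep=\X_\ep(\nabla u_\ep+\Z(u_\ep))$,
\[
\int_U\phi_\ep(u_\ep^\lambda(t)-u_0^\lambda)\zeta=\int_0^t\langle\mathcal L(s),\zeta\rangle\,ds,\qquad \langle\mathcal L,\zeta\rangle=-\int_U\A_\ep\cdot\nabla\zeta-\int_\Gamma\psi u_\ep^\lambda\zeta,
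\]
for almost every $t$ and all $\zeta\in W^{1,p}(U)$. The definition for the effective problem is the same. Such solutions are obtained in the usual way by implicit time discretization \cite{AL}. Our estimates hold for all weak solutions, on events that depend only on the medium.

Fix a hydrostatic state $\bar u\ge1+\|u_0\|_\infty$, that is, a solution of $\nabla\bar u+\Z(\bar u)=0$ on $\overline U$. One can take $\bar u=(C+(1-\theta)\vec g\cdot x)^{1/(1-\theta)}$ if $\theta<1$, and $\bar u=e^{C+\vec g\cdot x}$ if $\theta=1$. For a non-decreasing Lipschitz function $H$ with $H(0)=0$, and for $r,v\ge0$, let
\[
B_H(r,v)=\int_v^rH(s-v)\,d(s^\lambda).
\]
We write $B$ when $H(s)=s$. Since $\lambda\le1$, one has $B(r,v)\ge c(r-v)^2$ on bounded sets. The first part of the next lemma is the chain rule of \cite{AL,Otto}.

\begin{lemma}\label{chain}
Under Assumption \ref{data}, let $0\le v\in L^\infty(U)\cap W^{1,p}(U)$. For almost every $t$,
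\begin{gather}
\int_U\phi_\ep B_H(u_\ep(t),v)=\int_U\phi_\ep B_H(u_0,v)+\int_0^t\langle\mathcal L,H(u_\ep-v)\rangle,\label{ch}\\
u_\ep(t)\le\bar u,\qquad \|u_\ep(t)-u_0\|_{L^2}^2+\int_0^t\|\nabla u_\ep\|_{L^p}^p\lesssim t .\label{en}
\end{gather}
The same holds for weak solutions of the effective problem.
\end{lemma}

\begin{proof}
Set $u_\ep=u_0$ and $\mathcal L=0$ for $t<0$, and let $\mathcal L^h(t)=h^{-1}\int_{t-h}^t\mathcal L$. The function $B_H(r,v)$ is convex in $r^\lambda$. So the backward difference quotient of the left-hand side of \eqref{ch} lies between $\langle\mathcal L^h(t),H(u_\ep(t-h)-v)\rangle$ and $\langle\mathcal L^h(t),H(u_\ep(t)-v)\rangle$. Both converge in $L^1$ to $\langle\mathcal L,H(u_\ep-v)\rangle$ as $h\to0$, which proves \eqref{ch}.

Take $v=\bar u$ and $H(s)=\min\{s_+/h,1\}$. On the set $\{0<u_\ep-\bar u<h\}$ we have
\[
\A_\ep\cdot\nabla(u_\ep-\bar u)\ge-\A_\ep\cdot(\Z(u_\ep)-\Z(\bar u))\ge-Ch|\A_\ep| .
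\]
The measure of this set tends to $0$ with $h$, so \eqref{ch} gives $u_\ep\le\bar u$. For the rest of \eqref{en}, take $v=u_0$ and $H(s)=s$, and use \eqref{a1} or \eqref{b1} with Young's inequality.
\end{proof}

We will compare $u_\ep$ and $u$ with one discrete solution of the effective problem. A small source on the boundary keeps it away from vacuum, where $\Z$ is not Lipschitz.

\begin{lemma}\label{scheme}
Under Assumption \ref{data}, let $\tau\le1/2$ with $T/\tau\in\mathbb N$, and let $V_0=\max\{u_0,\tau\}$. For $1\le k\le T/\tau$ there are $V_k\in W^{1,p}(U)$ with $\tau\le V_k\le\bar u$, and functions $0\le s_k\le C\tau^c$ on $\Gamma$, such that $\rho_k=V_k^\lambda$ and $J_k=\Xb(\nabla V_k+\Z(V_k))$ satisfy
\begin{gather}
\int_U\bar\phi\,\frac{\rho_k-\rho_{k-1}}\tau\,\zeta+\int_UJ_k\cdot\nabla\zeta+\int_\Gamma(\psi(\cdot,k\tau)\rho_k-s_k)\zeta=0\quad\text{for all }\zeta\in W^{1,p}(U),\label{disc}\\
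\|V_k-V_0\|_{L^2}^2+\tau\|\nabla V_k\|_{L^p}^p\le Ck\tau .\label{den}
\end{gather}
\end{lemma}

\begin{proof}
We use $s_k=2(|\Xb(\Z(\tau))|+\|\psi\|_\infty\tau^\lambda)(1-V_k)_+$. In \eqref{disc}, replace the unknown $V$ by $\hat V=\min\{\max\{V,\tau\},\bar u\}$ everywhere except in $\nabla V$, and add the term $\int_U|V-\hat V|^{p-2}(V-\hat V)\zeta$. The resulting operator on $W^{1,p}(U)$ is bounded, coercive and pseudomonotone, hence onto \cite[Chapter 2]{Lions}.

For a solution $V$, test first with $\zeta=(V-\bar u)_+$. All terms are non-negative, so $\int\zeta^p=0$. Next take $\zeta=(\tau-V)_+$. By monotonicity the flux term is at most $\int_\Gamma\Xb(\Z(\tau))\cdot\vec\nu\,\zeta$. Its sum with the boundary term is non-positive, and so is the first term. Again $\int\zeta^p=0$. Thus $V=\hat V$ solves \eqref{disc}.

For \eqref{den}, test with $V_k-V_0$, use $(\rho_k-\rho_{k-1})(V_k-V_0)\ge B(V_k,V_0)-B(V_{k-1},V_0)$ and \eqref{b1}, and sum over $k$.
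\end{proof}

The proof of the main theorem combines Lemma \ref{rec} with Otto's $L^1$ technique \cite{Otto} and a comparison of Crandall--Liggett type \cite{CL}.

\begin{theorem}\label{gas}
Let the medium be given by \eqref{medium}, and let Assumption \ref{data} hold. There is $\kappa=\kappa(n,\alpha_0,\alpha_N,\lambda,\theta)>0$ with the following property. Let $u$ be a weak solution of the effective problem. For every $K$ and all $\ep\in(0,1)$, with probability at least $1-C_K\ep^K$, every weak solution $u_\ep$ of \eqref{Pe} satisfies
\[
\essup_{0<t<T}\|u_\ep^\lambda(t)-u^\lambda(t)\|_{L^1(U)}\le\ep^\kappa .
\]
Moreover, $u$ is unique.
\end{theorem}

\begin{proof}
Choose $\tau\simeq\ep^{1/A_2}$ with $T/\tau\in\mathbb N$, and put $h=\tau^{A_1}$. We will fix first $A_1$ and then $A_2$, both large. Let $H(s)=\max\{-1,\min\{1,s/h\}\}$ and $\rho_\ep=u_\ep^\lambda$.

For $1\le k\le T/\tau$, apply Lemma \ref{rec} to $V_k$, with $Z(s)=\Z(\max\{s,\tau/2\})$ and $L=C/\tau$. For $A_2$ large we obtain, w.o.p. and for all $k$, functions $v_k\ge\tau/2$ and solenoidal fields $\Sol_k$. With $\hat q_k=\X_\ep(\nabla v_k+\Z(v_k))$, they satisfy $\|\nabla v_k\|_{L^p}\prec\tau^{-C}$ and
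\begin{equation}\label{vk}
\|v_k^\lambda-\rho_k\|_{L^1(U)}+\|v_k^\lambda-\rho_k\|_{L^1(\Gamma)}+\|\hat q_k-J_k-\Sol_k\|_{L^{p'}}\prec\tau^{-C}\ep^c .
\end{equation}
Define $H_k=H(u_\ep-v_k)$ and
\[
E_k(t)=\int_U\phi_\ep B_H(u_\ep(t),v_k)\quad(k\ge1),\qquad E_0(t)=\int_U\phi_\ep|\rho_\ep(t)-\rho_0| .
\]
We add \eqref{disc} with $\zeta=H_k$ to the time derivative of \eqref{ch}. This gives $E_k'=I_1+\dots+I_5$, where
\begin{align*}
I_1&=\frac1\tau\int_U\phi_\ep(\rho_k-\rho_{k-1})H_k,&
I_2&=\frac1\tau\int_U(\bar\phi-\phi_\ep)(\rho_k-\rho_{k-1})H_k,\\
I_3&=\int_U(J_k+\Sol_k-\hat q_k)\cdot\nabla H_k,&
I_4&=-\int_U(\A_\ep-\hat q_k)\cdot\nabla H_k,\\
I_5&=-\int_\Gamma\big(\psi(\cdot,t)\rho_\ep-\psi(\cdot,k\tau)\rho_k+s_k\big)H_k .
\end{align*}
We call a function of $t$ negligible if its norm in $L^1(0,T)$ is $\prec\tau^2$.

\medskip\noindent\textit{Estimate of $I_1$.}
Both $B_H(u_\ep,v_k)$ and $(\rho_\ep-v_k^\lambda)H_k$ are within $h^\lambda$ of $|\rho_\ep-v_k^\lambda|$. Let $\lambda A_1\ge3$ and let $A_2$ be large. By \eqref{vk}, the three quantities
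\begin{equation}\label{three}
E_k,\qquad \int_U\phi_\ep(\rho_\ep-\rho_k)H_k,\qquad \int_U\phi_\ep|\rho_\ep-\rho_k|
\end{equation}
differ by $\prec\tau^3$, uniformly in $t$. Write $\rho_k-\rho_{k-1}=(\rho_\ep-\rho_{k-1})-(\rho_\ep-\rho_k)$ and use $|H_k|\le1$. Then $I_1\le(E_{k-1}-E_k)/\tau$ up to a negligible term.

\medskip\noindent\textit{Estimate of $I_4$.}
Use \eqref{nota} for $\nabla u_\ep+\Z(u_\ep)$ and $\nabla v_k+\Z(v_k)$. The integrand vanishes unless $|u_\ep-v_k|<h$. In that case $|\Z(u_\ep)-\Z(v_k)|\le Ch/\tau$, because $v_k\ge\tau/2$. By \eqref{a4} and Young's inequality, the integrand is then at most
\[
-\frac Dh+\frac C\tau|\A_\ep-\hat q_k|\lesssim\tau^{-P'}h^\beta m .
\]
By \eqref{en}, $\iint_{U_T}m\prec\tau^{-C}$, with $C$ independent of $A_1,A_2$. We fix $A_1$ so large that the positive part of $I_4$ is negligible.

\medskip\noindent\textit{Estimates of $I_2$, $I_3$ and $I_5$.}
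We have $\|\nabla H_k\|_{L^p(U_T)}\prec h^{-1}\tau^{-C}$ and $\|\rho_k\|_{W^{1,p}}\le C\tau^{-C}$. So \eqref{weak} and \eqref{vk} show that $I_2$ and $I_3$ are negligible for $A_2$ large. Since $\psi(\rho_\ep-v_k^\lambda)H_k\ge0$, we also have $I_5\le C|t-k\tau|+C\tau^c$ up to a negligible term. We now fix $A_2$.

\medskip
Let $\mathcal E(t)$ be the sum over $k$ of the absolute values of all negligible terms. Then $\int_0^T\mathcal E\prec\tau$, and
\begin{equation}\label{ode}
E_k'\le\frac{E_{k-1}-E_k}\tau+C|t-k\tau|+C\tau^c+\mathcal E(t),\qquad 1\le k\le T/\tau .
\end{equation}
By \eqref{en}, \eqref{den} and \eqref{three}, we have $E_0(t)\prec(t+\tau)^{\lambda/2}$ and $E_k(0)\prec(k\tau)^{\lambda/2}$.

The functions $\Pi_k(t)=(t-k\tau)^2+\tau t+\tau$ satisfy $\Pi_k'=(\Pi_{k-1}-\Pi_k)/\tau$. By concavity, $(\Pi_k^b)'\ge(\Pi_{k-1}^b-\Pi_k^b)/\tau$ for $0<b<1$. Take $b=\min\{c,\lambda/4\}$, with $c$ from \eqref{ode}. For a suitable $K_0\prec1$, the functions
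\[
K_0(1+t)\Pi_k(t)^b+\int_0^t\mathcal E
\]
satisfy the reverse of \eqref{ode}, and they dominate $E_k$ when $t=0$ or $k=0$. By induction on $k$ they dominate $E_k$ everywhere. If $|t-k\tau|\le\tau$, then $\Pi_k(t)\le C\tau$. With \eqref{three} and \eqref{good}, we conclude that
\begin{equation}\label{close}
\max_k\ \essup_{(k-1)\tau<t<k\tau}\|\rho_\ep(t)-\rho_k\|_{L^1(U)}\prec\tau^b .
\end{equation}

The same argument applies to $u$. We use the last assertion of Lemma \ref{rec}, replace \eqref{a4} by \eqref{b2}, and note that $I_2=0$. Hence \eqref{close} also holds with $u^\lambda$ in place of $\rho_\ep$. This proves the estimate for any $\kappa<b/A_2$. Letting $\tau\to0$, it also shows that $u$ is unique.
\end{proof}

For Forchheimer laws and regular effective flows the exponent becomes explicit, and the estimate includes the mass flux $-\A_\ep$.

\begin{theorem}\label{half}
In the setting of Theorem \ref{gas}, let $\alpha_0=0$. Suppose that $u$ is positive and Lipschitz on $\overline{U_T}$, and that $\nabla u\in H^1(U_T)$. Let $\chi$ be given by Lemma \ref{two} for $Y=\nabla u+\Z(u)$. Then
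\[
\essup_{0<t<T}\|u_\ep-u\|_{L^2(U)}+\|\nabla(u_\ep-u-\chi)\|_{L^p(U_T)}+\|\A_\ep-\X_\ep(Y+\nabla\chi)\|_{L^2(U_T)}\prec\ep^{1/2}.
\]
\end{theorem}

\begin{proof}
Here $P=2$, so Lemma \ref{two} gives $\|\chi\|_\infty+\|\chi_t\|_\infty^2+\|\Res\|_{L^2}^2\prec\ep$. Put
\[
v=u+\chi,\quad w=u_\ep-v,\quad z=\Z(u_\ep)-\Z(u),\quad y=\nabla u_\ep+\Z(u_\ep),\quad \tilde y=Y+\nabla\chi,
\]
and use \eqref{nota}. Then $\nabla w=y-\tilde y-z$. W.o.p. we have $c\le v\le C$, and $0\le u_\ep\le C$ by \eqref{en}. Therefore $B(u_\ep,v)\simeq w^2$ and $|z|\le C(|w|+|\chi|)$. Also $\|\nabla w\|_{L^p(U_T)}\prec1$.

One has $(1+\lambda)B(r,v)=\lambda r^{1+\lambda}-(1+\lambda)r^\lambda v+v^{1+\lambda}$. We differentiate the first term by \eqref{ch}, and the second by using the Lipschitz function $v$ as a test function. Then we add the effective equation tested with $w$. The result is
\begin{align*}
\frac d{dt}\int_U\phi_\ep B(u_\ep,v)+\int_UD
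&=\int_U\big[(q-\tilde q+\Res)\cdot z-\Res\cdot(y-\tilde y)\big]-\int_\Gamma\psi(u_\ep^\lambda-u^\lambda)w\\
&\quad+\int_U(\bar\phi-\phi_\ep)(u^\lambda)_tw+\int_U\phi_\ep\big[(u^\lambda)_tw-(u_\ep^\lambda-v^\lambda)v_t\big].
\end{align*}
Write $a_0=a_0(x/\ep)$. Since $D\ge a_0|q-\tilde q|^2$,
\[
|(q-\tilde q+\Res)\cdot z|\le D/4+|\Res|^2+(1+a_0^{-1})|z|^2 .
\]
By \eqref{a2}, \eqref{a3} and $|\tilde y|\prec1$, we have $|y-\tilde y|\prec D^{1/2}+D^{1/p}$. As $p'\ge2$ and $\|\Res\|_\infty\prec1$, Young's inequality gives $|\Res||y-\tilde y|-D/4\prec|\Res|^2$. The boundary term is at most $C\|\chi\|_\infty$, because $\psi\ge0$. The next term has norm $\prec\ep$ in $L^1(0,T)$ by \eqref{weak}. By Taylor's formula, the last bracket is at most $C(w^2+\chi^2+\chi_t^2)$.

We are left with $C\int_U(1+a_0^{-1}+\phi_\ep)w^2$. By \eqref{weak} with $\zeta=w^2$, this is at most $C\int_U\phi_\ep w^2$, up to a term of norm $\prec\ep$ in $L^1(0,T)$. Thus
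\[
\frac d{dt}\int_U\phi_\ep B(u_\ep,v)+\frac12\int_UD\le C\int_U\phi_\ep B(u_\ep,v)+\mathcal E(t),\qquad \int_0^T|\mathcal E|\prec\ep,
\]
where $C$ is deterministic and independent of $\ep$. At $t=0$ we have $w=-\chi$. Gronwall's inequality and \eqref{good} give $\essup_t\|w\|_{L^2}^2+\iint_{U_T}D\prec\ep$. The bounds above for $q-\tilde q$, $y-\tilde y$ and $z$ now yield the assertion.
\end{proof}

\begin{example}\label{ex}
(a) Take an ideal gas with the two-term law in three dimensions. Then $\lambda=1/2$, $\theta=1$ and $p=3/2$. Let the permeability $k=e^{\G}$ be log-normal, and let $a_0$, $a_1$ be constant multiples of $k^{-1}$, $k^{-1/2}$, as in Ward's formula. For any variance of $\G$ and any $\delta>0$, the following hold w.o.p. One periodic sample of side $R$ gives $\Xb(\xi)$ with error $R^{-3/2+\delta}$. The density is within $\ep^\kappa$ of the effective density, where $\kappa>0$ is an absolute constant. Under the assumptions of Theorem \ref{half}, the errors are at most $\ep^{1/2-\delta}$.

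(b) Take $N=0$, $\lambda=1$, $\vec g=0$ and $\phi=1$. Then \eqref{Pe} is the equation $u_t=\nabla\cdot(a(x/\ep)|\nabla u|^{p-2}\nabla u)$ with $a=a_0^{1-p}$, and $P=\max\{p,p'\}$. Theorems \ref{eff}, \ref{steady} and \ref{gas} give algebraic rates for the cell, elliptic and parabolic problems, for all $1<p<\infty$ and $n\ge2$.
\end{example}

\begin{remark}\label{limits}
The exponents $\kappa$ in Theorems \ref{steady} and \ref{gas} are small and are not expected to be optimal. The regularity of $u$ in Theorem \ref{half} is assumed, not proved. Its order $1/2$ is the one that boundary layers impose on the gradient error in the linear theory \cite{AKM}. For the density one expects order $1$, which we do not obtain. The Gaussian structure enters through \eqref{borell}, so general media with a finite range of dependence are not covered. Neither is inflow, $\psi<0$, which the a priori estimates of \cite{CHK} allow.
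\end{remark}

\end{document}
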